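# Cayley graphs asymptotically attain the Moore bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C(d,k)$ be the largest order of a Cayley graph of degree $d$ and diameter at most $k$. We prove that $C(d,k)=(1+o(1))d^k$ for every fixed $k$, as $d\to\infty$ through all integers. We also prove that $C(d,k)=(d-1)^{k-o(k)}$ for every fixed $d\ge3$. Thus in every degree there are Cayley graphs $\Gamma$ with the asymptotically optimal diameter $(1+o(1))\log_{d-1}|\Gamma|$. Finally, $C(d,k)^{1/k}/(d-1)\to1$ whenever $d+k\to\infty$ with $d\ge 3$.

## 1. Introduction

For a finite group $G$ and a symmetric set $X=X^{-1}\subseteq G$, the Cayley graph $\mathrm{Cay}(G,X)$ joins $g$ to $gx$ for each $x\in X\setminus\{1\}$. Let $C(d,k)$ be the largest order of a Cayley graph of degree exactly $d$ and diameter at most $k$. For $d\ge 3$, the Moore bound gives

$$
C(d,k)\le M(d,k):=1+d\sum_{i=0}^{k-1}(d-1)^i\le \frac{d}{d-2}\,(d-1)^k. \tag{1}
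$$

The degree–diameter problem for Cayley graphs asks how close to (1) one can get; see the survey [MS].

### Previous results

**Fixed diameter.** Abas [A] proved that $C(d,2)>0.684\,d^2$ for all $d\ge360756$. His construction gives $\liminf_d C(d,2)/d^2\ge200/289$. For $k=3,4,5$, Erskine and Tuite [ET] showed that $\liminf_d C(d,k)/d^k$ is at least $0.25$, $0.096$ and $0.058$, respectively. For general $k$, the known constants are $k/3^k$ [MSSV], improved to $2k/3^k$ for odd $k$ [ET]. Bevan [B] obtained $1/(e^2k2^k)$ along an infinite sequence of degrees.

The constant $1$ was reached only along sparse sequences of degrees, and only in two nontrivial cases: $k=2$, by Šiagiová and Širáň [SS], and $k=3$, by Bachratý, Šiagiová and Širáň [BSS].

For unrestricted graphs, Cames van Batenburg and Korsky [CK] recently proved Bollobás's conjecture that the Moore bound is asymptotically attained for every fixed $k$. Their graphs are vertex-transitive, but their construction does not provide a regular group of automorphisms.

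**Fixed degree.** A random $d$-regular graph $\Gamma$ has diameter $(1+o(1))\log_{d-1}|\Gamma|$ [BF]. For Cayley graphs, the known bounds miss this by a constant factor. The graphs of [MSSV] have diameter roughly $\log_{d/3}|\Gamma|$. The Ramanujan graphs of [LPS] have diameter at most $(2+o(1))\log_{d-1}|\Gamma|$.

In a Ramanujan graph, *most* pairs of vertices are at distance $(1+o(1))\log_{d-1}|\Gamma|$ [LP, S], but the diameter can be larger by a factor $4/3$ [S]. Sardari [S] and Rivin and Sardari [RS] predict, from experiments, that random Cayley graphs of $\mathrm{PSL}_2(p)$ and $\mathrm{SL}_2(p)$ have asymptotically optimal diameter. To our knowledge, no family of Cayley graphs of any fixed degree $d\ge 3$ had been proved to have this property.

### New results

**Theorem 1 (fixed diameter).** For every fixed $k\ge2$,
$$C(d,k)\ge\bigl(1-O_k(d^{-1/(5k^3)})\bigr)\,d^k .$$
In particular, $\lim_{d\to\infty}C(d,k)/d^k=1$. The groups can be taken to be nilpotent.

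**Theorem 2 (large diameter).** There is an absolute constant $\gamma$ such that, for all $d\ge3$ and $k\ge2$,
$$C(d,k)\ge(d-1)^{\,k-\gamma k^{5/6}\ln k}.$$
In particular, for every fixed $d\ge3$ there are arbitrarily large $d$-regular Cayley graphs $\Gamma$ of diameter $(1+o(1))\log_{d-1}|\Gamma|$.

**Theorem 3 (uniformity in the diameter).** For every $0<\varepsilon<1$ there is $d_0$ such that $C(d,k)\ge((1-\varepsilon)d)^k$ for all $d\ge d_0$ and all $k\ge1$.

**Corollary 4.** As $d+k\to\infty$ with $d\ge3$, we have $C(d,k)^{1/k}/(d-1)\to1$.

The upper bound in Corollary 4 is (1). For the lower bound, fix $\varepsilon$, use Theorem 3 when $d\ge d_0$, and use Theorem 2 when $d<d_0$.

### Methods

For Theorem 1, we first adapt the odd–even idea of [CK] to unitriangular groups. This gives a set of the right size whose $k$-fold products cover *almost all* of a group. The main new step is Lemma 7. It shows that passing to the $k$-th direct power turns any such approximate solution in a solvable group into an exact one, at negligible cost.

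For Theorem 2, the difficulty is that only $d$ generators are available, whereas probabilistic covering arguments need many independent choices. We store these choices in the coordinates of the generators of a wreath product. Operating on one coordinate then disturbs the others. A second wreath product confines the disturbance to a subgroup that is cheap to repair.

### Notation

We write $S^k$ for a product set, $S^{\times k}$ for a Cartesian power, and $[g,h]=ghg^{-1}h^{-1}$. For a group $P$, let
$$P\wr\mathbb Z_n=P^{\mathbb Z_n}\rtimes\langle\theta\rangle,\qquad(\theta f\theta^{-1})(x)=f(x-1),$$
where $\theta$ has order $n$. For $g\in P$, let $\hat g\in P^{\mathbb Z_n}$ be the function equal to $g$ at $0$ and to $1$ elsewhere.

## 2. Fixed diameter

Throughout this section $k\ge2$ is fixed.

### 2.1 Covering almost all of a group

**Lemma 5.** For every prime power $q$ there are a group $N_q$ of order $q^{2k^2}$ and a symmetric set $S_q\subseteq N_q$ such that
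$$|S_q|\le q^{2k},\qquad |S_q^k|\ge(1-1/q)^{k(2k+1)}\,|N_q|.$$

*Proof.* Put $n=2k+1$, and let $U$ be the group of upper unitriangular $n\times n$ matrices over $\mathbb F_q$. Let $x_i(s)\in U$ have $s$ in position $(i,i+1)$ and zeros in all other off-diagonal positions. Let $E_1$ be generated by the $x_i(s)$ with $i$ odd, and $E_0$ by those with $i$ even. Both groups are abelian of order $q^k$.

Each superdiagonal entry is a homomorphism $U\to(\mathbb F_q,+)$. Hence
$$N_q=\{u\in U: u_{i,i+1}=0\text{ for all odd }i\}$$
is a normal subgroup of order $q^{k(2k+1)-k}=q^{2k^2}$, and it contains $E_0$. Define
$$S_q=\{aba^{-1}:a\in E_1,\ b\in E_0\}\subseteq N_q.$$
This set is symmetric and has at most $q^{2k}$ elements. Moving all factors from $E_1$ to the right shows that $(E_1E_0)^kE_1\subseteq S_q^kE_1$. It therefore suffices to prove
$$|(E_1E_0)^kE_1|\ge(q-1)^{k(2k+1)}. \tag{2}$$

Let $\tau_i$ be the transposition $(i\ \ i+1)$, and consider the word
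$$(\tau_1\tau_3\cdots\tau_{2k-1}\cdot\tau_2\tau_4\cdots\tau_{2k})^k\,\tau_1\tau_3\cdots\tau_{2k-1}. \tag{3}$$
View it as $n$ rounds of swaps on a row of $n$ tokens. A token starting at an odd position $i$ moves right for $n-i$ rounds, waits one round, and moves left for $i-1$ rounds. A token starting at an even position $i$ moves left for $i-1$ rounds, waits one round, and moves right for $n-i$ rounds. In both cases it ends at $n+1-i$. So (3) represents the reversal, which has $\binom n2=k(2k+1)$ inversions. Since (3) has exactly that many letters, it is a reduced word.

Now (2) follows from a standard fact, familiar from total positivity [L]. If $\tau_{i_1}\cdots\tau_{i_r}$ is reduced, then
$$(s_1,\dots,s_r)\mapsto x_{i_1}(s_1)\cdots x_{i_r}(s_r)$$
is injective on $(\mathbb F_q^*)^r$. We recall the proof.

Let $B$ be the group of invertible *lower* triangular matrices. By the Bruhat decomposition, the double cosets $BwB$ of distinct permutations $w$ are disjoint, and $B\tau_iB\cdot BwB=B\tau_iwB$ whenever $\tau_iw$ is longer than $w$. Also $x_i(s)\in B\tau_iB$ for $s\neq0$. Suppose two of our products are equal. Write them as $x_{i_1}(s_1)u=x_{i_1}(s_1')u'$, where $u,u'\in BwB$ and $w=\tau_{i_2}\cdots\tau_{i_r}$. If $s_1\ne s_1'$, then $u'=x_{i_1}(s_1-s_1')u\in B\tau_{i_1}wB$, a contradiction. So $s_1=s_1'$ and $u=u'$, and induction on $r$ finishes the proof. ∎

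### 2.2 From almost all to all

The next lemma is the easy solvable case of a type of factorization studied by Kozma and Lev [KL].

**Lemma 6.** If $N$ is a finite solvable group and $1\le x\le|N|$, then $N=AB$ for some subsets with $|A|\le2x$ and $|B|\le2|N|/x$.

*Proof.* We may assume $N\ne1$. Choose consecutive terms $N_1\lhd N_2$ of a composition series with $|N_1|\le x\le|N_2|$. The quotient $N_2/N_1$ is cyclic, say of order $r$ and generated by the image of $g$. Put $j=\lceil x/|N_1|\rceil\le r$, and choose a transversal $R$ with $N=N_2R$. Take
$$A=N_1\{1,g,\dots,g^{j-1}\},\qquad B=\{g^{ji}:0\le i<\lceil r/j\rceil\}\,R.$$
Then $AB=N$ and $|A|\le2x$. Also $|B|\le(2r/j)\,|N|/|N_2|\le2|N|/x$. ∎

**Lemma 7 (completion).** Let $N$ be a finite solvable group, let $S\subseteq N$ be symmetric, and write $|S^k|=(1-\eta)|N|$. Then $G=N^{\times k}$ has a symmetric subset $X$ with $X^k=G$ and
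$$|X|\le|S|^k+k(2^k+4)\,\eta^{1/k}\,|N|.$$

*Proof.* Let $Z=N\setminus S^k$. If $Z$ is empty, take $X=S^{\times k}$. Otherwise $x=\eta^{-1/k}$ lies in $[1,|N|]$, and we take $N=AB$ as in Lemma 6. For $1\le i\le k$, put
$$T_i=A^{\times(i-1)}\times Z\times A^{\times(k-i)},\qquad B_i=\{1\}^{\times(i-1)}\times B\times\{1\}^{\times(k-i)}.$$
Then
$$|T_i|\le\eta|N|(2x)^{k-1}=2^{k-1}\eta^{1/k}|N|,\qquad|B_i|\le2\eta^{1/k}|N|.$$
Let $X$ be the union of $S^{\times k}$ and all the sets $T_i^{\pm1}$ and $B_i^{\pm1}$. It is symmetric and satisfies the size bound.

Let $g=(g_1,\dots,g_k)\in G$. If no $g_i$ lies in $Z$, then $g$ is a product of $k$ elements of $S^{\times k}$. If some $g_i\in Z$, write $g_j=a_jb_j$ with $a_j\in A$ and $b_j\in B$ for each $j\ne i$. Then
$$g=(a_1,\dots,a_{i-1},g_i,a_{i+1},\dots,a_k)\prod_{j\ne i}(1,\dots,b_j,\dots,1).$$
This is one element of $T_i$ times one element of each of the $k-1$ sets $B_j$ with $j\ne i$. ∎

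### 2.3 Proof of Theorem 1

Let $d$ be large. Put $y=d^{1/(4k^2)}$ and $\delta=y^{-4/(5k)}=d^{-1/(5k^3)}$. Choose $q\in[y,3y)$ to be a power of $2$ if $d$ is odd, and a power of $3$ if $d$ is even. Let $p$ be the largest prime not exceeding $(1-\delta)y^2/q$.

For all large $x$, the interval $[x-x^{0.525},x]$ contains a prime [BHP]. Since $\delta\ge y^{-0.4}$, it follows that
$$(1-2\delta)y^2\le pq\le(1-\delta)y^2.$$

Take $N=N_p\times N_q$ and $S=S_p\times S_q$ from Lemma 5. The group $N$ is nilpotent, and
$$(1-O_k(\delta))\,d\le|N|\le(1-\delta)d,\qquad|S|^k\le|N|,\qquad|S^k|\ge(1-O_k(1/y))|N|.$$
Lemma 7 gives a symmetric set $X\subseteq G=N^{\times k}$ with $X^k=G$ and
$$|X|\le(1+O_k(y^{-1/k}))|N|\le d,$$
because $y^{-1/k}=o(\delta)$. Moreover $|G|\ge(1-O_k(\delta))d^k$.

It remains to make the degree exactly $d$. By the choice of $q$, the number $|G|-d$ is odd. Let $X'$ be a maximal symmetric subset of $G\setminus\{1\}$ that contains $X\setminus\{1\}$ and has size at most $d$. Suppose $|X'|<d$. Then maximality forces $|X'|=d-1$, and none of the $|G|-d$ elements outside $X'\cup\{1\}$ is an involution. These elements split into inverse pairs, contradicting the oddness of $|G|-d$. So $\mathrm{Cay}(G,X')$ has degree $d$ and diameter at most $k$. ∎

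**Remark (the bipartite problem).** Take $\mathrm{Cay}(G,X)$ of degree $d-1$ and diameter at most $k-1$. Every element of $G$ is a product of exactly $k-1$ elements of $X\cup\{1\}$, and also of exactly $k$. So $(X\cup\{1\})\times\{\bar1\}$ defines a bipartite Cayley graph on $G\times\mathbb Z_2$ of degree $d$ and diameter at most $k$. By Theorem 1, its order can be $(2+o(1))d^{k-1}$. This matches the bipartite Moore bound $2\sum_{i<k}(d-1)^i$.

## 3. Proof of Theorem 3

We use a butterfly-type construction, as in [MSSV, B], but with the graphs of Theorem 1 in each coordinate. Only a small proportion of the generators then need to move between coordinates.

Put $\delta=\varepsilon/15$, and fix $m\ge2$ with $(1-\delta)^m\le\delta$. By Theorem 1, or by complete graphs when $j=1$, we have $C(d,j)\sim d^j$ for each $j\le m^2$. This settles the case $k\le m^2$. For $k>m^2$, write $k=mn+r$ with $1\le r\le m$. Below, $d$ is large in terms of $\delta$ and $m$ only.

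Choose $\mathrm{Cay}(H,S)$ of degree $\lfloor(1-12\delta)d\rfloor$ and diameter at most $m-1$, with $|H|\ge((1-13\delta)d)^{m-1}$. Let $Z$ be a cyclic group of order $\lceil\delta d\rceil$. In $G_1=(H\times Z)\wr\mathbb Z_n$, take the generators
$$\hat s\quad(s\in S),\qquad(\hat z\,\theta^j)^{\pm1}\quad(z\in Z,\ -2\le j\le2).$$
The resulting Cayley graph has degree $d_1\le(1-2\delta)d+10$.

We claim that its diameter is at most $mn$. Consider an element $f\theta^x$, where $f\in(H\times Z)^{\mathbb Z_n}$ and $0\le x<n$. List $\{0,\dots,n-1\}$ as $x_0,\dots,x_{n-1}$ in the following order: first $0,1,\dots,x$, then $x+2,x+4,\dots$ increasing, then $\dots,x+3,x+1$ decreasing. Put $x_n=x$. Consecutive terms differ by at most $2$, and
$$f\theta^x=\prod_{i=0}^{n-1}\widehat{f(x_i)}\,\theta^{x_{i+1}-x_i}.$$
Each factor has the form $\hat h\cdot\hat z\theta^j$ with $h\in H$, $z\in Z$ and $|j|\le2$. It is therefore a product of at most $m$ generators, which proves the claim.

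Since $\delta\ge(1-\delta)^m$, we have
$$|G_1|\ge\bigl(((1-13\delta)d)^{m-1}\,\delta d\bigr)^n\ge((1-14\delta)d)^{mn}.$$
Since $d-d_1\ge2\delta d-10$, there is a Cayley graph of degree $d-d_1$, diameter at most $r$, and order at least $(\delta d)^r$. The Cartesian product of the two graphs is a Cayley graph of degree $d$ and diameter at most $k$. Finally $\delta^r\ge(1-\delta)^{m^2}\ge(1-\delta)^k$, so its order is at least
$$\delta^r((1-14\delta)d)^k\ge((1-15\delta)d)^k. \qquad ∎$$

## 4. Fixed degree

In this section **$\log$ means $\log_{d-1}$, and all implied constants are absolute**. The parameter $c$ is an integer larger than a suitable absolute constant.

Let
$$F=\langle t,a_1,\dots,a_{d-2}\mid a_1^2=\dots=a_{d-2}^2=1\rangle .$$
Each $w\in F$ is represented by a unique reduced word in the $d$ letters $t,t^{-1},a_1,\dots,a_{d-2}$, that is, a word in which no letter is followed by its inverse. Let $|w|$ be the length of this word. We seek large finite quotients of $F$ of small diameter.

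Put $a_{j,i}=t^ia_jt^{-i}$. For an interval $I$ of integers, let $F_I$ be generated by the $a_{j,i}$ with $i\in I$. Then $F=F_{\mathbb Z}\rtimes\langle t\rangle$, and $F_I$ is the free product of the groups $\langle a_{j,i}\rangle$ with $i\in I$. So we may define a homomorphism on $F_I$ by sending its generators to arbitrary elements of square $1$.

A word represents an element of $F_I$ if its $t$-exponent sum is zero and, for each letter $a_j$ in it, the preceding prefix has $t$-exponent sum in $I$.

### 4.1 Many words in a short interval

Put $b=2c^2+4c$.

**Lemma 8.** There is a set $W\subseteq F_{[0,2c]}$ of elements of even length at most $b$ such that
$$2c^2-O(c\ln c)\le\log|W|\le2c^2.$$

*Proof.* There are between $(d-1)^{c-3}$ and $(d-1)^{c-2}$ reduced words of length $c$ that begin and end with $t$. Choose a set $\mathcal U$ of at least $(d-1)^{c-3}/(2c+1)$ of them with the same $t$-exponent sum. Consider the words
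$$\prod_{i=1}^{c}\bigl(u_{2i-1}\,a_1\,u_{2i}^{-1}\,a_1\bigr),\qquad u_1,\dots,u_{2c}\in\mathcal U.$$
They are reduced, distinct, and of length $2c(c+1)$. Their $t$-exponent sums are zero, and all their prefixes have $t$-exponent sum in $[-c,c]$. Let $W$ consist of the conjugates $t^cwt^{-c}$ of these words $w$. Then $|W|=|\mathcal U|^{2c}$, and the claims follow. ∎

**Lemma 9.** There are a power $Q\ge4$ of $2$ with $\log Q=\Theta(c^2)$ and a homomorphism $\pi:F\to\mathrm{SL}_2(Q)$ with the following properties. The elements $\pi(a_j)$ are distinct and nontrivial. For all distinct $w,w'\in W$, the matrix $\pi(w'w^{-1})$ fixes no nonzero vector.

*Proof.* Let $\mathbb F$ be the field of characteristic $2$ with $d\le|\mathbb F|<2d$. In $\mathrm{SL}_2(\mathbb F[T])$, consider the subgroups
$$E^+=\left\{\begin{pmatrix}1&sT\\0&1\end{pmatrix}:s\in\mathbb F\right\},\qquad E^-=\left\{\begin{pmatrix}1&0\\sT&1\end{pmatrix}:s\in\mathbb F\right\}.$$
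An alternating product of $r\ge1$ nontrivial elements of $E^+$ and $E^-$ has a nonzero coefficient of $T^r$, so it is not the identity.

Fix $1\ne\sigma\in E^-$ and distinct $e_1,\dots,e_d\in E^+$. By the previous observation, the involutions $\sigma_j=e_j\sigma e_j^{-1}$ generate a free product of $d$ groups of order $2$. Hence
$$a_j\mapsto\sigma_j,\qquad t\mapsto\sigma_{d-1}\sigma_d$$
embeds $F$ in $\mathrm{SL}_2(\mathbb F[T])$. The entries of the image of $w$ have degree at most $6|w|$.

Reduce modulo an irreducible polynomial of degree $24b+1$. This gives $\pi$, with $Q=|\mathbb F|^{24b+1}$, such that $\pi(w)\ne1$ whenever $1\le|w|\le4b$. In particular, the $\pi(a_j)$ are distinct and nontrivial.

Every involution of $F$ is conjugate to some $a_j$, and so has odd length. For distinct $w,w'\in W$, the element $g=w'w^{-1}$ is nontrivial and has even length at most $2b$. Thus $g^2\ne1$, and so $\pi(g)^2\ne1$. On the other hand, a matrix in $\mathrm{SL}_2(Q)$ with a nonzero fixed vector is unipotent, and in characteristic $2$ its square is $1$. ∎

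### 4.2 Covering an auxiliary group

We next cover a finite group almost optimally, using the freedom to choose the images of the $a_{j,i}$ independently. We need a standard random-translates argument, in the spirit of [ER].

**Lemma 10.** Let $Y$ be a finite abelian group with $|Y|\ge4$, and let $A\subseteq Y$ have density $\mu>0$. Then $Y=AY_1\cdots Y_r$ for some $r\le1+\log(\mu^{-1}\ln|Y|)$ and some sets $Y_i=\{1,y_{1,i},\dots,y_{d-2,i}\}\subseteq Y$, where repetitions are allowed.

*Proof.* For independent uniform $y_1,\dots,y_{d-2}\in Y$, the complement of $A\{1,y_1,\dots,y_{d-2}\}$ has expected density $(1-\mu)^{d-1}$. Make a choice that does at least this well, and iterate. After $r$ steps the complement has density at most $\exp(-\mu(d-1)^r)$. This is less than $1/|Y|$ once $(d-1)^r>\mu^{-1}\ln|Y|$. ∎

**Proposition 11.** There are a finite group $H$, integers $\ell\ge L\ge1$, and a homomorphism $\varphi:F_{[0,L]}\to H$ such that:

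1. every element of $H$ equals $\varphi(w)$ for some $w\in F_{[0,L]}$ with $|w|\le\ell$;
2. every element of $H$ is a product of five commutators;
3. the elements $\varphi(a_1),\dots,\varphi(a_{d-2})$ are distinct and nontrivial;
4. $\log|H|=\Theta(c^3)$, $\;L=O(c^2)$, and $\ell\le\log|H|+O(c^2\ln c)$.

*Proof.* Let $K=\mathrm{SL}_2(Q)$ act diagonally on $V=(\mathbb F_Q^2)^{\times c}$, and put $H=V\rtimes K$. Then $\log|K|=O(c^2)$, while $\log|V|$ and $\log|H|$ are $\Theta(c^3)$.

Let $U^+$ and $U^-$ be the upper and lower unitriangular subgroups of $K$. Every matrix in $K$ with nonzero lower left entry lies in $U^+U^-U^+$. Any other matrix acquires such an entry on right multiplication by a nontrivial element of $U^-$. Hence
$$H=VU^+U^-U^+U^-. \tag{4}$$
Each of these five factors is an elementary abelian $2$-group. If $g=\mathrm{diag}(\xi,\xi^{-1})$ with $\xi\ne0,1$, then $y\mapsto[y,g]$ is a bijection on each factor. This proves (2) of the proposition.

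*Growth.* Suppose $A\subseteq H$ and $|A||W|\le|V|$. We claim that some $v\in V$ satisfies
$$|A\cdot v\pi(W)v^{-1}|\ge\tfrac12|A||W|. \tag{5}$$
Choose $v$ uniformly, and consider the map $(g,w)\mapsto gv\pi(w)v^{-1}$ on $A\times W$. Distinct pairs $(g,w)$ and $(g',w')$ collide only if $w\ne w'$ and
$$v\,\pi(w'w^{-1})\,v^{-1}=g'^{-1}g.$$
By Lemma 9, $\pi(w'w^{-1})$ commutes with no nontrivial element of $V$, so at most one $v$ solves this equation. The expected number of unordered collisions is therefore at most $(|A||W|)^2/(2|V|)\le\frac12|A||W|$. This gives (5).

Let $s=\lfloor\log|V|/\log|W|\rfloor$, so that $1\le s=O(c)$. Apply (5) $s$ times, starting from $\{1\}$. This is legitimate because the set obtained after $i$ steps has at most $|W|^i$ elements. We get $v_1,\dots,v_s\in V$ such that
$$A^*=\prod_{i=1}^sv_i\pi(W)v_i^{-1}\quad\text{satisfies}\quad|A^*|\ge\Bigl(\frac{|W|}2\Bigr)^s\ge\frac{|V|}{2^s|W|}.$$

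*Completion.* By the pigeonhole principle, $A^*\supseteq\kappa A$ for some $\kappa\in K$ and some $A\subseteq V$ of density $\mu\ge1/(2^s|W||K|)$ in $V$. Note that $\log(\mu^{-1}\ln|V|)=O(c^2)$. Apply Lemma 10 to $A\subseteq V$, and also to the subset $\{1\}$ of each of the other four factors in (4). We obtain
$$H=A^*Y_1\cdots Y_r,\qquad r=O(c^2), \tag{6}$$
where $Y_i=\{1,y_{1,i},\dots,y_{d-2,i}\}$ and every $y_{j,i}$ has square $1$.

*The homomorphism.* Put $R=2c+1$ and $L=sR+r$. Define $\varphi$ by
$$
\begin{aligned}
\varphi(a_{j,\,(i-1)R+x})&=v_i\,\pi(a_{j,x})\,v_i^{-1}&&(1\le i\le s,\ 0\le x<R),\\
\varphi(a_{j,\,sR+i-1})&=y_{j,i}&&(1\le i\le r),\\
\varphi(a_{j,L})&=1.
\end{aligned}
$$
Property (3) follows from Lemma 9. By (6), every element of $H$ is the image under $\varphi$ of a word
$$w_1t^R\,w_2t^R\cdots w_st^R\;e_1t\,e_2t\cdots e_rt\;t^{-L}\in F_{[0,L]},$$
with $w_i\in W$ and $e_i\in\{1,a_1,\dots,a_{d-2}\}$. Its length is at most $\ell:=sb+r+2L$, which proves property (1).

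Finally, $r$ and $L$ are $O(c^2)$, and Lemma 8 gives
$$sb\le\frac{b}{\log|W|}\log|H|\le\Bigl(1+O\Bigl(\frac{\ln c}c\Bigr)\Bigr)\log|H|=\log|H|+O(c^2\ln c).$$
This proves property (4). ∎

### 4.3 Passing to a quotient of $F$

The map $\varphi$ is defined only on a subgroup of $F$. The next proposition turns it into a quotient of $F$ itself with almost the same efficiency. Step 1 uses the commutator device of B. H. Neumann and H. Neumann [NN].

**Proposition 12.** Suppose $H$, $\varphi$ and $\ell\ge L\ge 1$ satisfy properties (1)–(3) of Proposition 11. Then for every odd $m\ge3$ and every $n\ge11L$, there is a Cayley graph of degree $d$, of order at least $|H|^{mn}$, and of diameter at most
$$n\bigl(m\ell+O(mL+\ell)\bigr).$$

*Proof.* Let the dihedral group $D$ of order $2m$ act naturally on $\mathbb Z_m$, and put
$$P=(H_0\times\dots\times H_{m-1})\rtimes D,$$
where $D$ permutes the copies $H_y$ of $H$. Identify $H$ with $H_0$. Let $\rho\in D$ be the rotation with $\rho H_y\rho^{-1}=H_{y+1}$. Since $m$ is odd, there are reflections $\alpha,\beta\in D$ with $(\alpha\beta)^2=\rho$.

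Extend $\varphi$ to a homomorphism $F_{\mathbb Z}\to P$ as follows. Keep its values on $F_{[0,L]}$, and set
$$\varphi(a_{1,-2L})=\alpha,\qquad\varphi(a_{1,3L})=\beta.$$
Extend these assignments periodically by $\varphi(a_{j,i+n})=\varphi(a_{j,i})$, and send all remaining generators to $1$. Thus $\varphi(a_{j,i})\ne1$ only if $i$ is congruent modulo $n$ to an element of
$$\Sigma=\{-2L\}\cup[0,L]\cup\{3L\}.$$

Define $\Phi:F\to P\wr\mathbb Z_n$ by
$$\Phi(t)=\theta,\qquad\Phi(w)(x)=\varphi(t^{-x}wt^x)\quad(w\in F_{\mathbb Z},\ x\in\mathbb Z_n).$$
This is well defined by periodicity. It is a homomorphism because $\Phi(twt^{-1})(x)=\Phi(w)(x-1)$. Let $G=\Phi(F)$. Since $\Phi(a_j)(0)=\varphi(a_j)$, property (3) shows that the images of the $d$ letters are distinct and nontrivial. They define a Cayley graph of $G$ of degree $d$.

Say that an element has *cost at most $r$* if it equals $\Phi(w)$ for some $w$ with $|w|\le r$. We shall repeatedly use the identity
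$$\prod_{x=0}^{n-1}\theta^xf_x\theta^{-x}=f_0\theta\,f_1\theta\cdots f_{n-1}\theta . \tag{7}$$
If each $f_x$ has cost at most $r$, then this product has cost at most $n(r+1)$.

**Step 1: $\hat\rho$ has cost at most $24L$.** Let $z=(a_{1,-2L}\,a_{1,3L})^2$. Then $|z|=20L+4\le24L$, and
$$\Phi(z)(x)=\bigl(\varphi(a_{1,-2L-x})\,\varphi(a_{1,3L-x})\bigr)^2.$$
This is $1$ unless both factors are nontrivial. In that case $-2L-x$ and $3L-x$ are congruent to elements $i,i'\in\Sigma$. Then $i'-i\equiv5L\pmod n$ and $|i'-i|\le5L$. As $n>10L$, we get $i'-i=5L$, so $i=-2L$ and $x=0$. At $x=0$ the value is $(\alpha\beta)^2=\rho$. Hence $\Phi(z)=\hat\rho$.

**Step 2: every element of $\mathcal J:=H_0^{\mathbb Z_n}$ has cost $O(n\ell)$.** Let $h,h'\in H_0$, and choose words $w,w'$ for them by property (1). We have $[h,\rho]=h\cdot\rho h^{-1}\rho^{-1}$. The second factor lies in $H_1$, so it commutes with $H_0$. Hence $[[h,\rho],h']=[h,h']$. Since $\Phi(z)$ is supported at $0$, it follows that
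$$\Phi([[w,z],w'])=\widehat{[h,h']}.$$
This element has cost $O(\ell)$, because $L\le\ell$. By property (2), every $\hat h$ with $h\in H_0$ has cost $O(\ell)$. Now apply (7).

**Step 3: every element of $\mathcal B:=(H_0\times\dots\times H_{m-1})^{\mathbb Z_n}$ has cost at most $n(m\ell+O(mL+\ell))$.** Let $g\in H_0\times\dots\times H_{m-1}$. Since $\rho^m=1$, we can write
$$g=h_0\rho\,h_1\rho\cdots h_{m-1}\rho\qquad\text{with all }h_y\in H_0.$$
Choose $w_y\in F_{[0,L]}$ with $\varphi(w_y)=h_y$ and $|w_y|\le\ell$. Express each $w_y$ in the generators $a_{j,i}$ with $0\le i\le L$. Choose $u=a_{1,0}^{\epsilon_0}\cdots a_{1,L}^{\epsilon_L}$, with $\epsilon_i\in\{0,1\}$, so that each $a_{1,i}$ occurs an even number of times in
$$w^*=w_0w_1\cdots w_{m-1}u.$$
Then $|u|\le3L+1$, so
$$f=\Phi(w_0z\,w_1z\cdots w_{m-1}z\,u)$$
has cost at most $m\ell+O(mL)$. We claim that $f\in\hat g\mathcal J$.

At $x=0$ we have $f(0)=g\,\varphi(u)\in gH_0$. For $x\ne0$, Step 1 gives $f(x)=\varphi(t^{-x}w^*t^x)$. This involves only generators whose positions lie in the interval $[-x,L-x]$. There are two cases.

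* If this interval contains neither $-2L$ nor $3L$ modulo $n$, then $f(x)\in H_0$.
* If it contains one of them, then it contains no other element of $\Sigma$ modulo $n$. So only one generator $a_{1,i}$ in the interval has a nontrivial image. That image is an involution and occurs an even number of times, so $f(x)=1$.

This proves the claim.

The subgroup $\mathcal J$ is normal in $\mathcal B$ and is normalized by $\theta$. By the claim and (7), every coset of $\mathcal J$ in $\mathcal B$ contains an element of cost at most $n(m\ell+O(mL))$. Step 2 corrects the remaining error at cost $O(n\ell)$. In particular $\mathcal B\le G$, so $|G|\ge|H|^{mn}$.

**Step 4: the rest of $G$.** The map $P\to D/\langle\rho\rangle\cong\mathbb Z_2$ induces a homomorphism $P\wr\mathbb Z_n\to\mathbb Z_2\wr\mathbb Z_n$ with kernel $\mathcal B\cdot\langle\rho\rangle^{\mathbb Z_n}$. By Step 1 and (7), every element of $\langle\rho\rangle^{\mathbb Z_n}$ has cost $O(nmL)$. Together with Step 3, this shows that every element of the kernel has cost at most $n(m\ell+O(mL+\ell))$.

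In $\mathbb Z_2\wr\mathbb Z_n$, the images of $a_2,\dots,a_{d-2}$ are trivial, and the images of the $a_{1,i}$ commute. So every element of $G$ has the same image as a word
$$a_1^{\epsilon_0}t\,a_1^{\epsilon_1}t\cdots a_1^{\epsilon_{n-1}}t\cdot t^x,\qquad\epsilon_i\in\{0,1\},\quad0\le x<n.$$
This word has length at most $3n$, and the diameter bound follows. ∎

### 4.4 Proof of Theorem 2

Take $H$, $L$ and $\ell$ from Proposition 11, and let $m=2c+1$. Put $\Lambda=m\log|H|=\Theta(c^4)$. By Proposition 12 and property (4), there is an absolute constant $\gamma_1>0$ such that, with
$$\Delta=\Lambda+\gamma_1c^3\ln c,$$
the following holds. For every $n\ge11L$, there is a Cayley graph of degree $d$, diameter at most $n\Delta$, and order at least $(d-1)^{n\Lambda}$.

We have $11L\Delta\le\gamma_2c^6$ for an absolute constant $\gamma_2$. Given $k$ larger than an absolute constant, choose
$$c=\lfloor(k/\gamma_2)^{1/6}\rfloor,\qquad n=\lfloor k/\Delta\rfloor.$$
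Then $n\ge11L$ and $n\Delta\le k$. Therefore
$$\log C(d,k)\ge n\Lambda\ge k\,\frac\Lambda\Delta-\Lambda\ge k-O\Bigl(\frac{k\ln c}c\Bigr)-O(c^4)=k-O(k^{5/6}\ln k).$$
For the remaining bounded values of $k\ge2$, enlarge $\gamma$ until the claimed bound is at most $1$. The complete graph $K_{d+1}$ then suffices. ∎

## 5. Open questions

Theorem 1 determines $C(d,k)$ up to a factor $1+o(1)$, whereas Theorem 2 determines only its exponential growth rate in $k$. It is natural to ask whether the error $O(k^{5/6}\ln k)$ can be reduced to $O(\ln k)$, which would match random regular graphs [BF]. Also, the groups in Theorem 2 are built for the purpose. Our method does not address the prediction of [S, RS] that random generators of $\mathrm{SL}_2(p)$ give asymptotically optimal diameter.
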